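\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\db}{\underline{\partial}}
\newcommand{\tg}{\tilde\gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}

\title{Partially ordered models with long memory:\\ the critical decay for uniqueness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how fast the kernels of a partially ordered model must forget the remote past to guarantee a unique consistent chain. On $\ZZ^d$ the critical decay of the variations is $n^{-d/2}$. First, we prove a criterion that tolerates this decay and contains, for local kernels, the Dobrushin and disagreement percolation criteria of Deveaux and Fern\'andez. On $\ZZ$ we show that uniqueness holds if the logarithmic variations are eventually below $c/\sqrt n$ with $c<2\sqrt2$. Second, we construct in every dimension a translation-invariant non-null model with variations $O(n^{-d/2})$ and two phases. For $d=1$ this proves the conjecture of Berger, Conache, Johansson and \"Oberg that $g$-measures have a finite critical constant. The constant lies between $2\sqrt2$ and $75$.
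\end{abstract}

\section{Framework}

A partially ordered model prescribes, at each site of a partially ordered set, the law of the color of that site given its past. Probabilistic cellular automata, Bayesian networks and chains with complete connections ($g$-measures) are of this form. Deveaux and Fern\'andez \cite{DF} developed the general theory and proved three criteria for uniqueness of the consistent chain.

These criteria allow little long-range dependence. Let $v_n$ and $r_n$ be the largest change in a single-site kernel, in variational distance and in logarithm respectively, caused by the past beyond distance $n$. In terms of these numbers, bounded uniformity covers the case of $\ZZ$ with $\sum r_n<\infty$. Dobrushin's criterion on $\ZZ^d$ needs $\sum n^{d-1}v_n<\infty$, hence $v_n=o(n^{-d})$. Disagreement percolation needs Markovian kernels.

More is known for positive translation-invariant kernels on $\ZZ$. The stationary chain is unique if $\sum_n e^{-r_1-\dots-r_n}=\infty$ (Berbee \cite{Be}), if $\sum r_n^2<\infty$ (Johansson and \"Oberg \cite{JO}), or if $r_n=o(n^{-1/2})$ (Johansson, \"Oberg and Pollicott \cite{JOP}; see also \cite{Hu}). The best constant so far is due to Berger, Conache, Johansson and \"Oberg \cite{BCJO}, who require $\limsup\sqrt n\,r_n<2$. In the other direction, Bramson and Kalikow \cite{BK} gave the first example of non-uniqueness, and Berger, Hoffman and Sidoravicius \cite{BHS} gave examples with $\sum r_n^{2+\eps}<\infty$. It is conjectured in \cite{BCJO} that non-uniqueness occurs with $r_n=O(n^{-1/2})$. That paper also asks whether $2$ is the critical constant, and whether uniqueness persists, with some constant, when the variations of the kernel replace those of its logarithm.

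We present three results.
\begin{itemize}
\item[(i)] \emph{Square-root criterion.} On $\ZZ^d$, and on any order with doubling geometry, uniqueness follows from a finite-size condition together with variations smaller than a constant times the inverse square root of the volume.
\item[(ii)] \emph{Logarithmic criterion.} On $\ZZ$, uniqueness holds if $\liminf(\log n)^{-1}\sum_{k<n}r_k^2<8$. This contains all the uniqueness conditions of the previous paragraph and needs no translation invariance. It shows that $2$ is not the critical constant.
\item[(iii)] \emph{Phase coexistence at the critical decay.} For every $d$ and $\eps>0$ there is a non-null model on $\ZZ^d$ with $v_n\le\eps n^{-d/2}$ and two phases. Thus the exponent in (i) is optimal, the conjecture of \cite{BCJO} is true, and the answer to the last question above is no.
\end{itemize}

Several tools come from earlier work. Block couplings with Hellinger estimates are taken from \cite{JOP,BCJO}. The finite-size condition is in the spirit of the constructive criterion of Maes and Shlosman \cite{MS}, and we iterate it by path coupling. Polyanskiy and Wu \cite{PW} refine percolation bounds for Bayesian networks in a different direction, through contraction of information. As in \cite{BK,BHS}, the kernels in (iii) are sums of weak signals, one for each scale. The new element is that a scale stores a large number and receives only bounded corrections to it. The analysis is a Peierls-type sum over paths.

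\section{Set-up and examples}

\subsection{The issue}

Let $(S,\le)$ be a countably infinite partially ordered set of sites, $E$ a finite set of colors and $\Omega=E^S$. For each $x\in S$ we are given a probability $\gamma_x(\cdot\mid\omega)$ on $E$ that depends measurably on $(\omega_y)_{y<x}$. By the construction theorem of \cite{DF}, such a family $\gamma$ is the same thing as a \emph{partially oriented specification} (POS). A \emph{partially oriented chain} (POC) for $\gamma$ is a probability measure $\mu$ on $\Omega$ with
\begin{equation}\label{eq:poc}
\mu\bigl(\omega_x=a\bigm|\omega_y,\ y\not\ge x\bigr)=\gamma_x(a\mid\omega)\qquad(x\in S,\ a\in E).
\end{equation}
We ask when there is only one POC. We call $\gamma$ \emph{non-null} if $\inf_{x,a,\omega}\gamma_x(a\mid\omega)>0$. For continuous translation-invariant kernels on $\ZZ$, the translation-invariant POCs are the $g$-measures, also called Doeblin measures.

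\subsection{A benchmark example}\label{ss:bench}

Let $S=\ZZ^2$ with the coordinatewise order and $E=\{-1,1\}$. Let $m_k(x)$ be the sign of the sum of $\omega_y$ over the sites $y<x$ with $\|x-y\|_1\le2^k$, the sign of $0$ being $0$. For $\beta>0$ and $\lambda\ge0$ put
\begin{equation}\label{eq:ising}
\gamma_x(a\mid\omega)\;\propto\;\exp\Bigl[a\Bigl(\beta(\omega_{x-e_1}+\omega_{x-e_2})+\lambda\sum_{k\ge1}2^{-k}m_k(x)\Bigr)\Bigr].
\end{equation}
For $\lambda=0$ this is the POMM-Ising model of \cite{DF} in zero field.

\section{Formal definitions}

\subsection{Geometrical aspects}

Throughout, $S$ carries a time function $\tau:S\to\ZZ$ and a metric $\rho$. Write $B(x,n)$ for closed balls and $V(n)=\sup_x|B(x,n)|$. We assume that $V(n)<\infty$ and that, for some integer $M$,
\begin{itemize}
\item[(a)] $\rho(x,y)\le\tau(y)-\tau(x)$ whenever $x\le y$;
\item[(b)] for each integer $n\ge1$, every ball of radius $4n$ is covered by $M$ balls of radius $n$.
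\end{itemize}
In particular $V(4n)\le MV(n)$. On $\ZZ^d$ we use the coordinatewise order, the sum of the coordinates as $\tau$, and the supremum distance. Then $V(n)=(2n+1)^d$ and $M=4^d$.

The \emph{$n$-past} of $x$ is the finite set $\db^nx=\{y<x:\tau(x)-\tau(y)\le n\}$. A POS has \emph{range} $n$ if each $\gamma_x$ depends only on $\db^nx$, and is \emph{local} if it has a finite range. A \emph{time box} is a finite set $\Lambda$ that contains every site lying between two of its sites.

\subsection{Probabilistic notions}

For a time box $\Lambda$ and $\sigma\in E^\Lambda$ let
\[
\gamma_\Lambda(\sigma\mid\omega)=\prod_{x\in\Lambda}\gamma_x(\sigma_x\mid\sigma\,\omega_{S\setminus\Lambda}).
\]
This measure is sampled site by site, in any order compatible with $\le$. Every POC satisfies $\mu(A)=\int\gamma_\Lambda(A\mid\omega)\,\mu(d\omega)$ for events $A$ depending on $\Lambda$ \cite{DF}.

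Condition \eqref{eq:poc} says that $\one_{\{\omega_x=a\}}-\gamma_x(a\mid\omega)$ is orthogonal to the local functions of the sites $y\not\ge x$. It therefore passes to weak limits when the kernels converge uniformly to continuous ones. For continuous kernels, the POCs thus form a compact convex set. This set is non-empty, since it contains the limit points of $\gamma_\Lambda(\cdot\mid\omega)$ as $\Lambda\uparrow S$. For translation-invariant continuous kernels on $\ZZ^d$ it contains a translation-invariant measure, by the Markov--Kakutani theorem.

We write $\|p-p'\|=\sup_A|p(A)-p'(A)|$ for the variational distance, and $\|p-p'\|_\Delta$ for the distance between the marginals on $\Delta$. The Hellinger distance is given by $H(p,p')^2=1-\sum_a\sqrt{p(a)p'(a)}$.

\begin{definition}
For $n\ge0$, the \emph{variations} $v_n$, $h_n$ and $r_n$ of $\gamma$ are the suprema of
\[
\|p-p'\|,\qquad H(p,p'),\qquad \max_a|\log p(a)-\log p'(a)|
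\]
over $p=\gamma_x(\cdot\mid\omega)$ and $p'=\gamma_x(\cdot\mid\eta)$, with $x\in S$ and $\omega=\eta$ on $\db^nx$.
\end{definition}

All three sequences are non-increasing. If all kernels are at least $\delta>0$, then
\begin{equation}\label{eq:compare}
\sqrt8\,h_n\le r_n\le v_n/\delta .
\end{equation}
The first inequality follows from $\sqrt{pp'}=\frac12(p+p')/\cosh(\frac12\log\frac p{p'})$ and $1/\cosh u\ge1-u^2/2$.

\begin{definition}\label{def:inf}
For an integer $L\ge1$, the \emph{influence} $I_\gamma(L)$ is the supremum of
\[
\|\gamma_\Lambda(\cdot\mid\omega)-\gamma_\Lambda(\cdot\mid\eta)\|_{\Lambda\cap\{\tau>t+L\}}
\]
over $t\in\ZZ$, $z\in S$, time boxes $\Lambda\subset\{t<\tau\le t+2L\}$, and configurations $\omega,\eta$ that differ only on a set $D\subset B(z,L)\cap\{t-L<\tau\le t\}$.
\end{definition}

\section{Results}

This section contains the statements. The proofs are in Sections \ref{sec:uniq} and \ref{sec:coex}.

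\subsection{Uniqueness criteria}

\begin{theorem}[Square-root criterion]\label{thm:sqrt}
A POS $\gamma$ has exactly one POC if, for some $L\ge1$,
\begin{equation}\label{eq:crit}
I_\gamma(L)\le\frac1{5M^2}\qquad\text{and}\qquad \sqrt{V(n)}\,h_n\le\frac1{30M^3}\quad\text{for all }n\ge L .
\end{equation}
\end{theorem}

On $\ZZ^d$ the second condition allows $h_n$ to be a small multiple of $n^{-d/2}$. To compare with \cite{DF}, let $\alpha_{y,x}$ be the largest variational distance between $\gamma_y(\cdot\mid\omega)$ and $\gamma_y(\cdot\mid\eta)$ when $\omega$ and $\eta$ differ only at $x$. The \emph{Dobrushin condition} is $\Gamma:=\sup_y\sum_{x<y}\alpha_{y,x}<1$. The \emph{disagreement percolation condition} on $\ZZ^d$ is that $\gamma$ has range $1$ and $v_0<p_c^+$, the critical parameter of oriented site percolation.

\begin{corollary}\label{cor:stab}
\begin{itemize}
\item[(i)] If $\sqrt{V(n+1)}\,h_n\le1/(30M^3)$ for all $n\ge0$, there is exactly one POC.
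\item[(ii)] Let $\tg$ be a local POS satisfying the Dobrushin or the disagreement percolation condition. Then $\tg$ satisfies \eqref{eq:crit} for some $L$. Moreover, there is $\delta>0$ such that uniqueness holds for every $\gamma$ that satisfies the second condition in \eqref{eq:crit} with this $L$ and has $\sup_{x,\omega}H(\gamma_x(\cdot\mid\omega),\tg_x(\cdot\mid\omega))\le\delta$.
\end{itemize}
\end{corollary}

The criteria of \cite{DF} also cover arbitrary orders, countable color spaces and non-local kernels satisfying the Dobrushin condition. Theorem \ref{thm:sqrt} does not replace them in that generality.

In one dimension no finite-size condition is needed.

\begin{theorem}[Logarithmic criterion]\label{thm:log}
A non-null POS on $\ZZ$ has exactly one POC if
\begin{equation}\label{eq:log}
\liminf_{n\to\infty}\frac1{\log n}\sum_{k<n}r_k^2<8 .
\end{equation}
In particular this holds if $\limsup\sqrt n\,r_n<2\sqrt2$.
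\end{theorem}

The conditions of \cite{Be,JO} and the condition $r_n=o(n^{-1/2})$ all make the left side of \eqref{eq:log} vanish. For Berbee's condition, note that it forces $r_n\to0$ and $r_1+\dots+r_n\le2\log n$ for infinitely many $n$.

\subsection{Phase coexistence}

\begin{theorem}\label{thm:coex}
Let $d\ge1$ and $0<q\le3/10$. There is a translation-invariant POS on $\ZZ^d$ with three colors and all kernels at least $0.99q$, which has two distinct translation-invariant POCs and satisfies
\begin{equation}\label{eq:vn}
v_n\le12\sqrt q\,\Bigl(\frac{81d}{4n}\Bigr)^{d/2}\qquad(n\ge1).
\end{equation}
It can be chosen with $I_\gamma(1)$ arbitrarily small. For $d=1$ and $q=3/10$ it satisfies $r_n\le75/\sqrt n$.
\end{theorem}

By \eqref{eq:compare}, $\sqrt{V(n)}\,h_n$ is bounded in these examples. So on $\ZZ^d$, Theorem \ref{thm:sqrt} becomes false if $1/(30M^3)$ is replaced by a large enough constant.

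\begin{corollary}\label{cor:sharp}
Let $S=\ZZ$, and allow all finite color spaces.
\begin{itemize}
\item[(i)] Let $c^*$ be the infimum of $\limsup\sqrt n\,r_n$ over the non-null translation-invariant POS with more than one translation-invariant POC. Then $2\sqrt2\le c^*\le75$.
\item[(ii)] Let $u_n\ge0$ and suppose that $\sqrt n\,u_n$ has a limit $\ell\in[0,\infty]$. Uniqueness holds for all non-null POS with $v_n\le u_n$ for large $n$ if and only if $\ell=0$.
\end{itemize}
\end{corollary}

Part (i) combines Theorems \ref{thm:log} and \ref{thm:coex}. In (ii), use \eqref{eq:compare} and Theorem \ref{thm:log} if $\ell=0$, and Theorem \ref{thm:coex} with $54\sqrt q<\ell$ otherwise.

Thus the threshold for $v_n$ is known exactly. We do not determine the value of $c^*$. We also leave open whether \eqref{eq:log} is optimal up to its constant for irregular sequences, for which $\sqrt n\,r_n$ oscillates between $0$ and $\infty$.

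\section{Application: uniqueness in the benchmark example}

Consider \eqref{eq:ising} with $\lambda>0$. The model is not Markovian. At least $4^{k-1}$ sites $y<x$ satisfy $2^{k-1}<\|x-y\|_1\le2^k$. Each of them can change $m_k(x)$, and all terms of the field are non-decreasing in $\omega_y$. So $\alpha_{x,y}\ge c\,2^{-k}$ for these sites, with $c=c(\beta,\lambda)>0$, and $\Gamma=\infty$. Neither the Dobrushin nor the disagreement percolation criterion applies.

On the other hand, the logarithm of the kernel is $2$-Lipschitz in the field. Hence $r_n\le8\lambda/n$ and $\sqrt{V(n)}\,h_n\le9\lambda$ for $n\ge1$. As $\lambda\to0$ the kernels converge uniformly to those of the model with $\lambda=0$, which has $\Gamma=\tanh2\beta<1$. By Corollary \ref{cor:stab}(ii), for every $\beta$ the POC is unique when $\lambda$ is small.

\section{Proofs of the uniqueness criteria}\label{sec:uniq}

The hypotheses of both theorems make the kernels continuous, so a POC exists. For uniqueness we use an additive form of the bounded uniformity criterion.

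\begin{lemma}\label{lem:bu}
Suppose there is $c<1$ such that every finite $\Delta\subset S$ lies in a time box $\Lambda$ with $\|\gamma_\Lambda(\cdot\mid\omega)-\gamma_\Lambda(\cdot\mid\eta)\|_\Delta\le c$ for all $\omega,\eta$. Then there is at most one POC.
\end{lemma}

\begin{proof}
Let $\mu,\nu$ be POCs and let $A$ depend on $\Delta$. The function $\gamma_\Lambda(A\mid\cdot)$ has oscillation at most $c$, so $|\mu(A)-\nu(A)|\le c\|\mu-\nu\|$. Taking the supremum over local events gives $\|\mu-\nu\|\le c\|\mu-\nu\|$.
\end{proof}

\subsection{Square-root criterion}

In the setting of Definition \ref{def:inf}, let $U$ be the set of sites $y$ such that $y\ge x$ for some $x\in D$. We use two facts.
\begin{itemize}
\item[(F1)] The set $\Lambda\cap U$ is a time box. By (a), it is contained in $B(z,4L)$.
\item[(F2)] No site outside $U$ has a site of $U$ in its past. So $\Lambda\setminus U$ can be sampled first, and its law is the same under $\omega$ and under $\eta$.
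\end{itemize}

\begin{lemma}\label{lem:hell}
Suppose $H(\gamma_x(\cdot\mid\omega),\tg_x(\cdot\mid\omega))\le h$ for all $x,\omega$. Then
\[
\|\gamma_\Lambda(\cdot\mid\omega)-\tg_\Lambda(\cdot\mid\omega)\|\le\sqrt{2|\Lambda|}\,h,\qquad
|I_\gamma(L)-I_{\tg}(L)|\le2\sqrt{2V(4L)}\,h .
\]
\end{lemma}

\begin{proof}
We may assume $h\le1$. Let $A=\sum_\sigma\sqrt{\gamma_\Lambda(\sigma\mid\omega)\tg_\Lambda(\sigma\mid\omega)}$. Summing out one maximal site at a time gives $A\ge(1-h^2)^{|\Lambda|}$. By Cauchy--Schwarz, the variational distance is at most $\sqrt{1-A^2}\le\sqrt{2|\Lambda|}\,h$.

For the second bound, condition on the colors in $\Lambda\setminus U$. By (F2), the distance in Definition \ref{def:inf} is at most an average of such distances for the box $\Lambda\cap U$, with boundary conditions that still differ only on $D$. By (F1) and the first bound, each of these is at most $I_{\tg}(L)+2\sqrt{2V(4L)}\,h$. Now exchange $\gamma$ and $\tg$.
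\end{proof}

\begin{lemma}\label{lem:square}
If $\tg$ has range $L$, then $I_{\tg}(4L)\le M^2I_{\tg}(L)^2$.
\end{lemma}

\begin{proof}
Let $G_m$ be the supremum of $\|\tg_\Lambda(\cdot\mid\omega)-\tg_\Lambda(\cdot\mid\eta)\|_{\Lambda\cap\{\tau>t+2mL\}}$ over $t$, time boxes $\Lambda\subset\{\tau>t\}$, and $\omega,\eta$ that differ only within the intersection of $\{\tau\le t\}$ with a ball of radius $4L$. Then $G_0\le1$ and $I_{\tg}(4L)\le G_2$. It suffices to prove $G_{m+1}\le M I_{\tg}(L)\,G_m$.

Sites with $\tau\le t-L$ do not affect $\tg_\Lambda$. By (b) and the triangle inequality we may therefore assume, at the cost of a factor $M$, that $\omega$ and $\eta$ differ only on a set $D\subset B(z,L)\cap\{t-L<\tau\le t\}$.

Consider the two marginals on $\Lambda'=\Lambda\cap\{t+L<\tau\le t+2L\}$. Their distance is at most $I_{\tg}(L)$, and they coincide on $\Lambda'\setminus U$ by (F2). Couple them identically on $\Lambda'\setminus U$ and, conditionally on these colors, optimally on $\Lambda'\cap U$. The copies then disagree with probability at most $I_{\tg}(L)$, and only inside $B(z,4L)$.

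Since the range is $L$, the conditional law on $\Lambda\cap\{\tau>t+2L\}$ depends only on the colors in $\Lambda'$ and on the boundary condition in $\{\tau>t+L\}$, where $\omega=\eta$. If the copies agree on $\Lambda'$, these conditional laws are equal. Otherwise their distance on $\{\tau>t+2(m+1)L\}$ is at most $G_m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sqrt}]
Put $\eps=1/(5M^2)$. Let $n\ge L$ satisfy $I_\gamma(n)\le\eps$. Define $\tg_x$ by evaluating $\gamma_x$ with a fixed color outside $\db^nx$. Then $\tg$ has range $n$, and Lemma \ref{lem:hell} applies with $h=h_n$. Since
\begin{equation}\label{eq:err}
2\sqrt{2V(16n)}\,h_n\le2\sqrt2\,M\sqrt{V(n)}\,h_n\le\eps/2,
\end{equation}
Lemmas \ref{lem:hell} and \ref{lem:square} give $I_{\tg}(n)\le3\eps/2$ and
\[
I_\gamma(4n)\le M^2(3\eps/2)^2+\eps/2\le\eps .
\]
By induction, $I_\gamma(n)\le\eps$ for all $n=4^kL$.

Let $\Delta$ be finite. Choose such an $n$, together with $z$ and $t$, so that $\Delta\subset B(z,n)\cap\{t+n<\tau\le t+2n\}$. The set
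\[
\Lambda=\{y:\tau(y)>t\text{ and }y\le x\text{ for some }x\in\Delta\}
\]
is a time box contained in $B(z,3n)$. With $\tg$ as above, $\tg_\Lambda(\cdot\mid\omega)$ depends only on the colors in $B(z,4n)\cap\{t-n<\tau\le t\}$. By (b), any two boundary conditions give laws on $\Delta$ at distance at most $MI_{\tg}(n)$. Returning to $\gamma$ costs at most $\eps/2$, by Lemma \ref{lem:hell} and \eqref{eq:err}. The total is at most $2M\eps\le2/5$, and Lemma \ref{lem:bu} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:stab}]
(i) Compare $\gamma$ with the POS of range $0$ obtained by fixing the whole past. Its influence vanishes, so Lemma \ref{lem:hell} gives $I_\gamma(1)\le2\sqrt{2MV(1)}\,h_0\le1/(5M^2)$.

(ii) Let $\tg$ have range $R\ge1$, so that its variations vanish for $n\ge R$. By Lemma \ref{lem:hell} it suffices to show that $I_{\tg}(L)\to0$. In the setting of Definition \ref{def:inf}, couple the two copies optimally site by site. They can disagree only in $B(z,4L)$. Let $\pi(y)$ be the probability of disagreement at $y$.

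Under the Dobrushin condition, $\pi(y)\le\sum_{x\in\db^Ry}\alpha_{y,x}\pi(x)$ whenever $\tau(y)>t$. Hence $\pi(y)\le\Gamma^k$ if $\tau(y)>t+kR$.

Under the percolation condition, a site of $\Lambda$ disagrees only if a site of its $1$-past does, and then with conditional probability at most $v_0$. So if $\tau(y)>t+L$, then $\pi(y)$ is at most the probability that an open oriented path of $L$ sites ends at $y$, in site percolation of density $v_0$. For $v_0<p_c^+$ this probability decays exponentially in $L$ \cite{AB,Me}.

In both cases $I_{\tg}(L)\le V(4L)\,Ce^{-cL}$ with $c>0$, and $V$ grows at most polynomially by (b).
\end{proof}

\subsection{Logarithmic criterion}

Here $S=\ZZ$. The next lemma bounds the overlap of two laws by the Hellinger exponent $W/8$, up to lower-order terms. The estimate used in \cite{BCJO} has $W/4$, which accounts for the change from $2$ to $2\sqrt2$.

\begin{lemma}\label{lem:overlap}
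Let $\omega=\eta$ on $(t-m,t]$, let $\Lambda=(t,t+b]$, and put $W=\sum_{k=m}^{m+b-1}r_k^2$. Then
\[
1-\|\gamma_\Lambda(\cdot\mid\omega)-\gamma_\Lambda(\cdot\mid\eta)\|\ge\exp\Bigl(-\frac W8-\frac{\sqrt W}2-\frac{r_mW}{24}\Bigr).
\]
\end{lemma}

\begin{proof}
For $\sigma\in E^\Lambda$ and $1\le i\le b$, let $p_i$ and $p_i'$ be the factors at site $t+i$ of $\gamma_\Lambda(\sigma\mid\omega)$ and $\gamma_\Lambda(\sigma\mid\eta)$. Put $u_i=\frac12\log(p_i/p_i')$, so that $|u_i|\le r_{m+i-1}/2$. The product $P(\sigma)=\prod_i\frac12(p_i+p_i')$ is a probability on $E^\Lambda$, and
\[
\min\Bigl(\prod_ip_i,\prod_ip_i'\Bigr)=P(\sigma)\,\frac{e^{-|\sum_iu_i|}}{\prod_i\cosh u_i}\ge P(\sigma)\,e^{-|\sum_iu_i|-W/8}.
\]
Under $P$, the variables $\tanh u_i=(p_i-p_i')/(p_i+p_i')$ are martingale differences, with total variance at most $W/4$. As $|u-\tanh u|\le|u|^3/3$, the $P$-expectation of $|\sum_iu_i|$ is at most $\sqrt W/2+r_mW/24$. Sum over $\sigma$ and apply Jensen's inequality.
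\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:log}]
Choose $\kappa>1/8$ and $\theta\in(0,1)$ such that
\begin{equation}\label{eq:theta}
\kappa\sum_{i<n}r_i^2\le\theta\log n\qquad\text{for infinitely many }n .
\end{equation}
Choose $\kappa'\in(1/8,\kappa)$ and an integer $J$ with $(1+2/J)\kappa'\le\kappa$. By \eqref{eq:theta} and monotonicity, $r_m\to0$. So there are $c>0$ and a multiple $N$ of $J$ such that the bound in Lemma \ref{lem:overlap} is at least $ce^{-\kappa'W}$ for all $m\ge N$ and all $W$. Fix an integer $\ell$ so large that $K=(J+1)\ell$ satisfies $c\ell/2>K^\theta$. Set
\[
n_k=NK^k,\qquad T_k=(1+1/J)\,n_k,\qquad w_k=\sum_{n_k\le i<n_{k+1}}r_i^2 .
\]
Note that $\ell T_k=T_{k+1}-n_{k+1}$. Let $\pi_k$ be the infimum of $1-\|\gamma_\Lambda(\cdot\mid\omega)-\gamma_\Lambda(\cdot\mid\eta)\|_\Delta$ over all $\omega,\eta$ and all intervals $\Lambda$ of length $T_k$, where $\Delta$ consists of the last $n_k$ sites of $\Lambda$. Non-nullness gives $\pi_0>0$.

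We couple two copies on an interval of length $T_{k+1}$ as follows. Make up to $\ell$ successive trials. Each trial extends both copies by $T_k$ sites, so that the last $n_k$ sites agree with conditional probability at least $\pi_k$. After the first success, couple the whole remainder of the interval optimally. If all trials fail, continue independently. Each extension has the correct marginals given the joint history, so this is a coupling.

The remainder contains the last $n_{k+1}$ sites. Lemma \ref{lem:overlap} applies to it with $m=n_k$ and
\[
W\le\sum_{n_k\le i<T_{k+1}}r_i^2\le(1+2/J)\,w_k ,
\]
because $(r_i)$ is non-increasing and $n_{k+1}-n_k\ge n_{k+1}/2$. Therefore
\[
\pi_{k+1}\ge\bigl(1-(1-\pi_k)^\ell\bigr)\,ce^{-\kappa w_k}\ge\tfrac c2\min(\ell\pi_k,1)\,e^{-\kappa w_k}.
\]
Put $z_k=\min(\ell\pi_k,1)$ and $a_k=\frac12c\ell e^{-\kappa w_k}$, so that $z_{k+1}\ge\min(a_kz_k,1)$. With $\Pi_0=1$ and $\Pi_k=a_0\cdots a_{k-1}$, induction gives
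\[
z_k\ge z_0\,\Pi_k\big/\max_{i\le k}\Pi_i .
\]
If $n$ satisfies \eqref{eq:theta} and $n_k\le n<n_{k+1}$, then $\Pi_k\ge(c\ell/2)^k(NK^{k+1})^{-\theta}$. So $(\Pi_k)$ is unbounded, and $\Pi_k=\max_{i\le k}\Pi_i$ for infinitely many $k$. For these $k$ we have $\pi_k\ge z_0/\ell$, and Lemma \ref{lem:bu} applies.
\end{proof}

\section{Proof of phase coexistence}\label{sec:coex}

At the critical decay, a signal sent from one scale to the next is misread with a probability that does not tend to zero. A sign that is simply copied from scale to scale is therefore lost. Instead, scale $j$ will store a number $\phi_j\in[-j/2,j/2]$. It recovers this number from scale $j-1$, and adds a noisy correction of size at most $1$ that points towards $\phi_{j+1}$. A misreading then shifts $\phi_j$ only by a quantity of order one, and later corrections undo the shift.

\subsection{The kernels}

Let $E=\{0,1,2\}$. Scale $j\ge1$ uses the color $c(j)$, equal to $1$ for odd $j$ and to $2$ for even $j$. Put
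\[
n_j=9^jN,\qquad \eps_j=4\sqrt{q/n_j^d},\qquad
Q_j(x)=\{y\in\ZZ^d:\ n_j<x_i-y_i\le2n_j\text{ for all }i\}.
\]
The integer $N$ is taken so large that $\sum_j\eps_j\le q/100$. Note that $|Q_j(x)|=n_j^d$ and $\eps_{j+1}\le\eps_j/3$. Write $[u]_R=\max(-R,\min(u,R))$.

We define functions $\phi_j(x)$ and $s_j(x)$ of $\omega$ by $\phi_0=0$ and, for $j\ge1$,
\begin{align}
\phi_j(x)&=\Biggl[\frac1{n_j^d}\sum_{y\in Q_j(x)}\Biggl(\phi_{j-1}(y)+\frac1{\eps_j}\Bigl(\one_{\{\omega_y=c(j)\}}-q-\sum_{\substack{1\le k<j\\ c(k)=c(j)}}\eps_ks_k(y)\Bigr)\Biggr)\Biggr]_{j/2},\label{eq:phi}\\
s_j(x)&=\bigl[\phi_{j+1}(x)-\phi_{j-1}(x)\bigr]_1 .\notag
\end{align}
The recursion is well founded: the inner sum in \eqref{eq:phi} has $k\le j-2$, so it involves only $\phi_0,\dots,\phi_{j-1}$. The kernels are
\begin{equation}\label{eq:ker}
\gamma_x(i\mid\omega)=q+\sum_{j:\,c(j)=i}\eps_js_j(x)\qquad(i=1,2),
\end{equation}
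and color $0$ receives the remaining mass. They are translation invariant. Colors $1$ and $2$ have probabilities in $[0.99q,1.01q]$, and color $0$ has probability at least $1-2.01q\ge q$. As $N\to\infty$ the kernels converge uniformly to a constant kernel, so $I_\gamma(1)\to0$ by Lemma \ref{lem:hell}.

\subsection{The variations}

By induction, $\phi_j(x)$ depends only on sites $y<x$ with $\tau(x)-\tau(y)\le2d(n_1+\dots+n_j)\le\frac94dn_j$. So $s_j(x)$ depends only on sites $y<x$ with $\tau(x)-\tau(y)\le\frac{81}4dn_j$.

Given $n\ge1$, let $j$ be the least index with $\frac{81}4dn_j>n$. Then
\[
\eps_j\le4\sqrt q\,\Bigl(\frac{81d}{4n}\Bigr)^{d/2}.
\]
Changing $\omega$ outside $\db^nx$ does not change $s_k(x)$ for $k<j$. Hence the probabilities of colors $1$ and $2$ change by at most $\frac94\eps_j$ each, and the sum of the two absolute changes is at most $3\eps_j$. This gives \eqref{eq:vn}. For $d=1$ and $q=3/10$ it gives
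\[
r_n\le\max\Bigl(\frac{9/4}{0.297},\frac3{0.397}\Bigr)\,\frac{18\sqrt{0.3}}{\sqrt n}\le\frac{75}{\sqrt n}.
\]

\subsection{The two phases}

Fix $J\ge3$. Set $\phi_J\equiv J/2$, use this value in the definition of $s_{J-1}$, and set $s_j\equiv0$ for $j\ge J$. This leaves $\phi_0,\dots,\phi_{J-1}$ unchanged. Formula \eqref{eq:ker} now defines a local translation-invariant POS $\gamma^J$, and $\gamma^J\to\gamma$ uniformly as $J\to\infty$. Let $\mu_J$ be a translation-invariant POC for $\gamma^J$. Define the deficits
\[
D_j(x)=j/2-\phi_j(x)\in[0,j]\qquad(0\le j\le J),
\]
so that $D_0=D_J=0$. Define the noise variables
\[
\xi_y^i=\one_{\{\omega_y=i\}}-\gamma_y^J(i\mid\omega),\qquad
Z_j(x)=b_j\sum_{y\in Q_j(x)}\xi_y^{c(j)},\qquad
b_j=\frac1{\eps_jn_j^d}=\frac{\eps_j}{16q}.
\]

\begin{lemma}\label{lem:rec}
For $0<j<J$ and every configuration,
\begin{equation}\label{eq:rec}
e^{5D_j(x)}\le1+e^{-15/8-5Z_j(x)}\,\frac1{n_j^d}\sum_{y\in Q_j(x)}\bigl(e^{5D_{j-1}(y)}+e^{5D_{j+1}(y)}\bigr).
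\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:ker}, the term of index $y$ in \eqref{eq:phi} equals
\[
\phi_{j-1}(y)+s_j(y)+\frac{\xi_y^{c(j)}}{\eps_j}+\sum_{m\ge1}\frac{\eps_{j+2m}}{\eps_j}\,s_{j+2m}(y).
\]
The last sum has absolute value at most $\sum_{m\ge1}9^{-m}=1/8$. Since $[u]_1\ge\min(u,1)$, at the site $y$ we have
\[
\phi_{j-1}+s_j\ge\min(\phi_{j+1},\phi_{j-1}+1)=\tfrac j2+\tfrac12-\max(D_{j-1},D_{j+1}).
\]
Averaging over $y$ and using $[u]_{j/2}\ge\min(u,j/2)$, we obtain
\[
D_j(x)\le\max\Bigl(0,\ -\frac38-Z_j(x)+\frac1{n_j^d}\sum_{y\in Q_j(x)}\max\bigl(D_{j-1}(y),D_{j+1}(y)\bigr)\Bigr).
\]
Convexity of the exponential gives \eqref{eq:rec}.
\end{proof}

A \emph{path of length $\ell\ge0$} is a sequence $(j_0,x^0),\dots,(j_\ell,x^\ell)$ such that, for every $k<\ell$,
\[
0<j_k<J,\qquad |j_{k+1}-j_k|=1,\qquad x^{k+1}\in Q_{j_k}(x^k).
\]
Its \emph{weight} is $w=\prod_{k<\ell}n_{j_k}^{-d}$ and its \emph{noise} is $Y=\sum_{k<\ell}Z_{j_k}(x^k)$. The paths of length $\ell$ with a given starting point have total weight at most $2^\ell$.

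\begin{lemma}\label{lem:noise}
For every fixed path of length $\ell$, we have $\mu_J(e^{\pm5Y})\le e^{1.075\,\ell}$.
\end{lemma}

\begin{proof}
First let $u_y^i$, for $i=1,2$ and $y$ in a finite set $F$, be real numbers with $|u_y^i|\le1/10$. We claim that
\begin{equation}\label{eq:mart}
\mu_J\Bigl(\exp\sum_{y,i}u_y^i\xi_y^i\Bigr)\le\exp\Bigl(0.55\,q\sum_{y,i}(u_y^i)^2\Bigr).
\end{equation}
Take $y$ maximal in $F$ and condition on the sites $y'\not\ge y$. This fixes all the terms with index other than $y$, and also $p_i=\gamma^J_y(i\mid\omega)\le1.01q$. By \eqref{eq:poc}, the factor at $y$ has conditional expectation
\[
e^{-\sum_ip_iu_y^i}\Bigl(1+\sum_ip_i(e^{u_y^i}-1)\Bigr)\le\exp\sum_ip_i\bigl(e^{u_y^i}-1-u_y^i\bigr).
\]
Since $e^u-1-u\le0.52u^2$ for $|u|\le1/10$, the claim follows by induction on $|F|$.

Next, the windows $Q_{j_k}(x^k)$ of a path that belong to the same scale are disjoint. Indeed, let $k<k'<\ell$ and $j_k=j_{k'}=j$. Then $x^{k'}\le x^{k+1}$, so $x_1^{k'}<x_1^k-n_j$. Thus all points of $Q_j(x^{k'})$ have first coordinate less than $x_1^k-2n_j$, and no point of $Q_j(x^k)$ does.

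Consequently $Y=\sum_{y,i}\theta_y^i\xi_y^i$, where $\theta_y^i=\sum_{j\in A(y,i)}b_j$ and $A(y,i)$ is the set of scales of color $i$ that have a window of the path containing $y$. We have $\theta_y^i\le\sum_jb_j\le1/1600$. Since $b_{j+2}\le b_j/9$,
\[
(\theta_y^i)^2\le\sum_{j\in A(y,i)}b_j\Bigl(b_j+2\sum_{m\ge1}b_{j+2m}\Bigr)\le\frac54\sum_{j\in A(y,i)}b_j^2 .
\]
Each of the $\ell$ windows has $n_j^db_j^2=1/(16q)$, so $\sum_{y,i}(\theta_y^i)^2\le5\ell/(64q)$. Apply \eqref{eq:mart} with $u_y^i=\pm5\theta_y^i$, and note that $0.55\cdot125/64<1.075$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:coex}]
Iterate \eqref{eq:rec} $m$ times from $(2,0)$, stopping at the scales $0$ and $J$, where $e^{5D}=1$. Bound the factors $e^{5D}$ that remain by $e^{5J}$. This gives
\[
e^{5D_2(0)}\le\sum_{\ell<m}\ \sum_{\text{length }\ell}w\,e^{-15\ell/8-5Y}+e^{5J}\sum_{\text{length }m}w\,e^{-15m/8-5Y},
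\]
where the inner sums run over paths starting at $(2,0)$. By Lemma \ref{lem:noise}, the sum over the paths of length $\ell$ has expectation at most $(2e^{-0.8})^\ell\le0.9^\ell$. Letting $m\to\infty$, we get $\mu_J(e^{5D_2(0)})\le10$. Since $\phi_2=1-D_2$,
\[
\mu_J\bigl(\phi_2(0)\le0\bigr)\le10e^{-5}<1/10\qquad\text{for all }J\ge3 .
\]
This event is local and does not depend on $J$. Any weak limit point $\mu^+$ of $(\mu_J)$ is therefore a translation-invariant POC for $\gamma$ with $\mu^+(\phi_2(0)>0)\ge9/10$.

Now repeat the argument with $\phi_J\equiv-J/2$ and $D_j=j/2+\phi_j$. The truncations $[\cdot]_R$ are odd, so Lemma \ref{lem:rec} holds with $-Z_j$ in place of $Z_j$, and Lemma \ref{lem:noise} covers both signs. We obtain a translation-invariant POC $\mu^-$ for the same $\gamma$ with $\mu^-(\phi_2(0)<0)\ge9/10$. Hence $\mu^+\ne\mu^-$.
\end{proof}

\end{document}
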